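\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\C{{\mathbb C}}
\newcommand\E{{\mathbb E}}
\renewcommand\P{{\mathbb P}}
\newcommand\A{{\mathcal A}}
\newcommand\M{{\mathcal M}}
\newcommand\HH{{\mathcal H}}
\newcommand\Tr{\operatorname{Tr}}
\newcommand\dist{\operatorname{dist}}
\newcommand\beq{\begin{equation}}
\newcommand\eeq{\end{equation}}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{remark}[Theorem]{Remark}

\begin{document}

\title{A central limit theorem for the entanglement spectrum of gapped ground states}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, in any dimension $d\ge2$, the entanglement spectrum of a large convex region in a translation invariant gapped ground state is asymptotically Gaussian, with a variance given by a surface integral. No area law, Markov property or small parameter is assumed. The main tool is a normal approximation bound, valid for any finite region and any gapped ground state, in terms of conditional mutual informations. We deduce a second order expansion of the approximate Schmidt rank, and a central limit theorem for the spectrum of ground states subject to on-site noise and of finitely correlated states.
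\end{abstract}

\section{Introduction}

Let $\omega$ be a state of a quantum spin system on $\Z^d$, and let $\rho_A$ be its density matrix on a finite set $A$, with positive eigenvalues $p_1\ge p_2\ge\cdots$. The numbers $-\log p_j$ form the {\it entanglement spectrum} of $A$. We encode them in the random variable
\[
Z_A=-\log p_j\quad\text{with probability } p_j\, .
\]
Its mean $S(A)$ is the entanglement entropy, and its variance $V(A)$ is called the capacity of entanglement.

In 2008, Li and Haldane \cite{LH} proposed that the entanglement spectrum of a gapped ground state resembles the spectrum of a Hamiltonian living on the boundary $\partial A$. If so, $Z_A$ behaves like the thermal energy of a system of dimension $d-1$, and one expects it to be approximately Gaussian, with a variance proportional to the area of the boundary. The problem we address is whether this prediction follows from the spectral gap.

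So far, the gap has only been shown to imply upper bounds. Anshu, Harrow and Soleimanifar \cite{AHS} proved that most of the mass of $Z_A$ lies in an interval of length $|\partial A|^{1/2}$, up to logarithmic factors. They presented this as evidence for the Li--Haldane picture, and explained the exponent by comparing the state with independent entangled pairs along the boundary. The recent preprint \cite{OAI} on the two-dimensional area law removes the logarithms: its Section 3 gives exponential tails for $(Z_A-S(A))/|\partial A|^{1/2}$, and in particular $V(A)=O(|\partial A|)$. These results give neither a limit law nor a limit for the variance.

Finer statements have required further hypotheses. Kato and Brand\~ao \cite{KB} obtain a boundary Hamiltonian in dimension two from a strong form of the area law. The second order expansions of Datta, Pautrat and Rouz\'e \cite{DPR} for correlated states rest on an analyticity assumption, and the Gaussian bounds of Bao and March \cite{BM} for holographic states rest on the smoothness of the R\'enyi entropies near the index $1$. A gap does not guarantee such regularity, since these entropies may obey a volume law below the index $1$ (Kuwahara \cite{Ku}). Finally, the central limit theorems for quantum lattice systems \cite{GV,CBGAS} concern sums of local observables, and $-\log\rho_A$ is not known to be such a sum.

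We prove the prediction for every translation invariant gapped ground state of a finite range interaction and every convex body $P\subset\R^d$, $d\ge2$. With $A_L=LP\cap\Z^d$,
\[
\frac{Z_{A_L}-S(A_L)}{L^{(d-1)/2}}\ \longrightarrow\ {\mathcal N}\big(0,\sigma^2(P)\big)\quad\text{in distribution,}
\]
where $\sigma^2(P)=\lim V(A_L)/L^{d-1}$ is an integral over $\partial P$. The order of magnitude of $S(A_L)$ plays no role in the proof.

The idea is to test $K_A=-\log\rho_A$ only against operators that annihilate the ground state vector $\Omega$. If $c\,\Omega=0$ and $c$ is supported in a set $X$, then $c$ commutes with $K_{A\setminus X}$, so that
\[
c\,K_A\Omega=c\,(K_A-K_{A\setminus X})\Omega\, .
\]
The vector $(K_A-K_{A\setminus X})\Omega$ is a conditional information. It is bounded uniformly in $A$, and it converges when $A$ increases to a half-space, because conditional entropy is monotone. The gap allows us to recover the law of $Z_A$ from these local tests.

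This scheme has classical models. The differential equation for the characteristic function is due to Stein and Tikhomirov \cite{St,Ti}, and its combination with a covariance identity and with a localization of discrete gradients follows the spirit of Chatterjee \cite{Ch08,Ch19}. The annihilating operators come from the filter of Kitaev \cite[Appendix D]{Ki} and Hastings \cite{Ha}; their absolute values are also used in \cite{OAI}. The convergence of the conditional information relies on the resolvent method of Petz, in the quantitative form of Carlen and Vershynina \cite{CV}.

The limit variance may vanish: for a stabilizer state, $Z_A$ is constant. We give a criterion for its positivity which involves only two sites. As a simple example, it shows that $\sigma^2(P)>0$ for the quantum Ising model in a strong transverse field, in every dimension $d\geq 2$.

Below, $a\ll b$ stands for $a\le Cb$, where $C$ depends only on the parameters $d,q,\ell,\gamma$ of the next section. All logarithms are natural.

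\section{Main results}\label{SecMR}

Each site of $\Z^d$ carries the space $\C^q$, $q\ge 2$. Let $\A_X$ be the algebra of operators supported in a finite set $X$, and let $\A$ be the norm closure of the union of these algebras. We write $|x|$ for the supremum norm, $B_r(x)=\{y\in\Z^d:|y-x|\le r\}$ and $B_r=B_r(0)$. The interaction is a family of self-adjoint operators $h_x\in\A_{B_\ell(x)}$ with $\|h_x\|\le1$. It generates a dynamics $(\tau_u)_{u\in\R}$ on $\A$.

Let $\omega$ be a $\tau$-invariant state, with GNS space $\HH$ and cyclic vector $\Omega$, and define $H$ by $e^{iuH}a\Omega=\tau_u(a)\Omega$. We call $\omega$ a {\it gapped ground state} if, for some $\gamma>0$,
\beq\label{gap}
H\ge\gamma\,(1-|\Omega\rangle\langle\Omega|)\, .
\eeq
For instance, any limit of unique ground states on growing tori with a uniform gap is of this kind. We say that a gapped ground state is invariant under a translation if both $\omega$ and the interaction are. A convex body is a compact convex set with non-empty interior. We denote by $\varsigma$ the surface measure and by $\nu(z)$ the outer unit normal, defined for $\varsigma$-almost every boundary point $z$.

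\begin{Theorem}\label{Thconvex}
Let $d\ge2$ and let $\omega$ be a translation invariant gapped ground state. There exists a bounded Borel function $v$ on the unit sphere such that, for any convex body $P$, the sets $A_L=LP\cap\Z^d$ satisfy
\[
\lim_{L\to\infty}\frac{V(A_L)}{L^{d-1}}=\sigma^2(P):=\int_{\partial P}v(\nu(z))\,\varsigma(dz)\, ,
\]
and $L^{-(d-1)/2}(Z_{A_L}-S(A_L))$ converges in distribution to ${\mathcal N}(0,\sigma^2(P))$.
\end{Theorem}

There is a similar result when the boundary is as large as the volume. It will be used for mixed states.

\begin{Theorem}\label{Thperiodic}
Let $d\ge1$, and let $\omega$ be a gapped ground state invariant under a subgroup $\Gamma$ of finite index in $\Z^d$. Let $E$ be a non-empty $\Gamma$-invariant proper subset of $\Z^d$. There exists $\sigma^2\ge0$ such that, for any convex body $P$, the sets $A_L=LP\cap E$ satisfy $V(A_L)/|A_L|\to\sigma^2$, and $|A_L|^{-1/2}(Z_{A_L}-S(A_L))$ converges in distribution to ${\mathcal N}(0,\sigma^2)$.
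\end{Theorem}

Both theorems come from an inequality which requires no invariance. To state it, we introduce our dependence coefficients. For disjoint finite sets, let $S(X|Y)=S(X\cup Y)-S(Y)$. This quantity is bounded in absolute value by $|X|\log q$, and it is non-increasing in $Y$ by strong subadditivity \cite{LR}. For infinite $Y$, we define it as the infimum over the finite subsets of $Y$. For $E\subset\Z^d$ and integers $1\le r\le R$, let
\[
\delta_x(E;r,R)=S\big(X\,\big|\,(E\cap B_R(x))\setminus X\big)-S\big(X\,\big|\,E\setminus X\big)\, ,\qquad X=E\cap B_r(x)\, .
\]
This is the mutual information between $X$ and $E\setminus B_R(x)$, conditionally on the rest of $E$. Two properties follow at once from the monotonicity in $Y$:
\begin{gather}
\delta_x(E;r,R)\downarrow0\quad\text{as }R\to\infty\, ,\label{delta1}\\
\delta_x(A;r,R)\le\delta_x(E;r,R)\quad\text{if }A\subset E\text{ and }A\cap B_R(x)=E\cap B_R(x)\, .\label{delta2}
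\end{gather}
Let $\partial E$ be the set of sites of $E$ having a nearest neighbour outside $E$, and let $\partial_rE=\{x:B_r(x)\cap\partial E\ne\emptyset\}$. For a finite non-empty set $A$, put
\[
\Theta_A(r,R)=\frac1{|\partial A|}\sum_{x\in\partial_rA}\delta_x(A;r,R)\, .
\]

\begin{Theorem}\label{Thbound}
Let $\omega$ be a gapped ground state, let $A$ be a finite non-empty set, and let $N=|\partial A|$. For all integers $1\le r\le R$ and all $t\in\R$,
\beq\label{mainbound}
\Big|\E\, e^{it(Z_A-S(A))}-e^{-t^2V(A)/2}\Big|\ll Nt^2\Big(\frac1r+\sqrt{r^d\,\Theta_A(r,R)}+R^{21d}\big(|t|^{1/2}+N^{-1/2}\big)\Big)\, .
\eeq
\end{Theorem}

\begin{remark}
Consider a family of sets for which $V(A)\ge cN$ and $\Theta_A(r,R)\le Cr^{b}R^{-a}$, with fixed positive $a,b,c,C$. Choosing $r$ and $R$ as small powers of $N$ in \eqref{mainbound} and using Esseen's smoothing inequality, we get a polynomial rate of convergence in Kolmogorov distance. Theorems \ref{Thconvex} and \ref{Thperiodic} come with no rate, because none is available in \eqref{delta1}. For non-convex shapes, or without invariance, we do not prove that $\Theta_A$ is small.
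\end{remark}

\section{Applications}

\subsection{Applications to the approximate Schmidt rank}

Fix $\varepsilon\in(0,1)$. Let $\chi_\varepsilon(A)$ be the least $n$ such that $p_1+\cdots+p_n\ge1-\varepsilon$. This is the least Schmidt rank, across the boundary of $A$, of a unit vector whose squared overlap with $\Omega$ is at least $1-\varepsilon$. Let also $S^\varepsilon_{\min}(A)=-\log p_n$, where $n$ is now the least integer such that $p_1+\cdots+p_n>\varepsilon$. The difference $\log\chi_\varepsilon(A)-S_{\min}^\varepsilon(A)$ is the entanglement spread, which is bounded from above in \cite{AHS}. Let $\Phi$ be the standard normal distribution function.

\begin{Proposition}
Under the assumptions of Theorem \ref{Thconvex},
\begin{align*}
\log\chi_\varepsilon(A_L)&=S(A_L)+\sigma(P)\,\Phi^{-1}(1-\varepsilon)\,L^{(d-1)/2}+o(L^{(d-1)/2})\, ,\\
S_{\min}^\varepsilon(A_L)&=S(A_L)-\sigma(P)\,\Phi^{-1}(1-\varepsilon)\,L^{(d-1)/2}+o(L^{(d-1)/2})\, .
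\end{align*}
In particular, the entanglement spread divided by $L^{(d-1)/2}$ tends to $2\sigma(P)\Phi^{-1}(1-\varepsilon)$.
\end{Proposition}

\noindent{\bf Proof.} The number $S_{\min}^\varepsilon(A)$ is a quantile of order $\varepsilon$ of $Z_A$, which gives the second expansion. At most $e^y$ eigenvalues are larger than or equal to $e^{-y}$, so $\chi_\varepsilon(A)\le e^y$ as soon as $\P(Z_A\le y)\ge1-\varepsilon$. In the other direction, $1-\varepsilon\le\P(Z_A\le y)+\chi_\varepsilon(A)e^{-y}$ for every $y$. Take $y=S(A_L)+(\sigma(P)\Phi^{-1}(1-\varepsilon)\pm\eta)L^{(d-1)/2}$, and let $L\to\infty$, then $\eta\to0$. \hfill$\square$

\subsection{Applications to noisy ground states and finitely correlated states}

The quantum Shannon--McMillan theorem \cite{BKSS} is a law of large numbers for the logarithms of the eigenvalues of an ergodic state restricted to a large box. The next result gives the fluctuations.

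\begin{Proposition}\label{noise}
Let $d\ge1$, let $\omega$ be a translation invariant gapped ground state, and let $\tilde\omega$ be obtained by applying at each site the same quantum channel, with finite-dimensional output. Define $\tilde Z_A$, $\tilde S(A)$, $\tilde V(A)$ from $\tilde\omega$. Then $\tilde V(B_L)/|B_L|$ has a limit $\sigma^2$, and $|B_L|^{-1/2}(\tilde Z_{B_L}-\tilde S(B_L))$ converges in distribution to ${\mathcal N}(0,\sigma^2)$.
\end{Proposition}

\noindent{\bf Proof.} By Stinespring's theorem, the channel consists in adding an ancilla in a pure state $e$, applying a unitary onto $\C^{q'}\otimes\C^{q'}$, and discarding the second factor. (Enlarging the output space only adds zero eigenvalues.) Give each ancilla the Hamiltonian $1-|e\rangle\langle e|$, and conjugate the whole interaction by the unitaries. Place the two factors attached to $(x_1,x')\in\Z\times\Z^{d-1}$ at the sites $(2x_1,x')$ and $(2x_1+1,x')$. After rescaling the interaction, we obtain a gapped ground state invariant under $\Gamma=2\Z\times\Z^{d-1}$, whose restriction to $\Gamma$ is $\tilde\omega$. Apply Theorem \ref{Thperiodic} with $E=\Gamma$ and $P=[-2,2]\times[-1,1]^{d-1}$. \hfill$\square$

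\medskip

There is no condition on the strength of the noise. Thus Proposition \ref{noise} covers the toric code at every error rate, including the decoding threshold. It also covers every $C^*$-finitely correlated state on $\Z$ with a primitive transfer operator. Indeed, such a state is obtained by an on-site partial trace from a purely generated state with the same transfer operator, and the latter is a gapped ground state by the results of Fannes, Nachtergaele and Werner \cite{FNW}.

\subsection{Applications to weakly interacting spins}

We start with a criterion for non-degeneracy.

\begin{Lemma}\label{positive}
Let $\omega$ be as in Theorem \ref{Thconvex}. Assume that there exist $y\ne0$, contractions $a\in\A_{\{0\}}$, $b\in\A_{\{y\}}$, and $\alpha\in(0,1)$ such that
\beq\label{crit}
\|a\Omega\|\,\|b\Omega\|\le\alpha\qquad\text{and}\qquad|\omega(ab)|\log(1/\alpha)>2\sqrt\alpha\, .
\eeq
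Then $\sigma^2(P)>0$ for every convex body $P$.
\end{Lemma}

\noindent{\bf Proof.} We use a three lines argument, as in \cite[Section 3]{OAI}. Let $A$ be a finite set containing $0$ but not $y$, and let $K_A=-\log\rho_A$, extended by zero on the kernel of $\rho_A$. Let $a_{jk}$ and $b_{jk}$ be the matrix elements of $a$ and $b$ between the Schmidt vectors of $\Omega$ on the two sides, and put
\[
f(z)=\sum_{j,k}p_j^{1/2-z}p_k^{1/2+z}a_{jk}b_{jk}\, .
\]
Then $f(0)=\omega(ab)$ and $f'(0)=\omega([K_A,ab])$. By the Cauchy--Schwarz inequality, $|f|\le\alpha$ on the line ${\rm Re}\,z=1/2$ and $|f|\le1$ on the line ${\rm Re}\,z=-1/2$. Hence $|\alpha^{-z}f(z)|\le\sqrt\alpha$ between these lines, and Cauchy's estimate gives
\[
\big|\omega([K_A,ab])+\omega(ab)\log(1/\alpha)\big|\le2\sqrt\alpha\, .
\]
Let $O_L$ be the sum of the translates of $ab$ by the $n_L$ sites $x\in A_L$ such that $x+y\notin A_L$. By \eqref{crit}, $|\omega([K_{A_L},O_L])|\ge cn_L$ for some $c>0$. On the other hand, the Cauchy--Schwarz inequality and the bound \eqref{varsum} below, applied to $O_L$ and $O_L^*$, give $|\omega([K_{A_L},O_L])|\le C(V(A_L)n_L)^{1/2}$. So $V(A_L)\ge(c/C)^2n_L$. Finally $\liminf n_L/L^{d-1}>0$, since each coset of $\Z y$ that meets $A_L$ contributes to $n_L$ and contains $O(L)$ points of $A_L$. \hfill$\square$

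\medskip

Now let $q=2$, let $a_x$ be the operator $|0\rangle\langle1|$ at the site $x$, and let $\omega_0$ be the product state with all spins equal to $|0\rangle$. Consider, up to normalization, the interaction
\[
h_x=a_x^*a_x+\lambda h'_x\, ,
\]
where $(h'_x)$ is a translation invariant interaction of finite range. For small $|\lambda|$ it has a unique ground state $\omega$, which is gapped \cite{Ya04,Ya05}, and translation invariant by uniqueness.

\begin{Proposition}
Let $d\geq 2$, and assume that $\kappa:=\sum_x\omega_0(a_0a_yh'_x)\ne0$ for some $y\ne0$. Then, for all small $\lambda\ne0$, the conclusion of Theorem \ref{Thconvex} holds with $\sigma^2(P)>0$ for every $P$.
\end{Proposition}

\noindent{\bf Proof.} Since $H\ge0$,
\[
0\le\sum_x\omega(a_0^*[h_x,a_0])\le-\|a_0\Omega\|^2+C|\lambda|\,\|a_0\Omega\|\, ,
\]
so $\|a_x\Omega\|\le C|\lambda|$ for all $x$. It follows that $\omega(b)=\omega_0(b)+O(\lambda)$ for each local $b$. By $\tau$-invariance,
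\[
0=\sum_x\omega([h_x,a_0a_y])=-2\omega(a_0a_y)-\lambda\kappa+O(\lambda^2)\, .
\]
Hence \eqref{crit} holds for small $\lambda\ne0$, with $a=a_0$, $b=a_y$ and $\alpha=C^2\lambda^2$. \hfill$\square$

\medskip

For the quantum Ising model, $h'_x=-\sum_{i=1}^d(a_x+a_x^*)(a_{x+e_i}+a_{x+e_i}^*)$, and $\kappa=-1$ for $y=e_1$.

\section{Proof of the results}

The proofs rest on two propositions. The first one is a covariance identity, and it is the only place where the gap is used. The second one localizes the modular Hamiltonian. We need some notation. Scalar products are linear in the second variable.

Call a set {\it admissible} if it is finite or has finite complement. For finite $A$, we have $\HH=\HH_A\otimes\HH_{A^c}$, where $\M_A:=\A_A$ is the algebra of all operators on the first factor, and its commutant $\M_{A^c}$ is the algebra of all bounded operators on the second one. So $\M_E$ is defined for every admissible $E$. It increases with $E$, and the algebras of disjoint sets commute. The reduced density operator $\rho_E$ of $\Omega$ on $\HH_E$ has finite rank. Let $K_E\in\M_E$ be equal to $-\log\rho_E$ on the support of $\rho_E$ and to zero on its kernel. For finite $A$, the law of $Z_A$ is the spectral measure of $K_A$ in $\Omega$. By the Schmidt decomposition,
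\beq\label{sym}
e^{itK_E}\Omega=e^{itK_{E^c}}\Omega\, .
\eeq

Let $k=4d+2$. For $a\in\A$, let $\|a\|_x$ be the least $M\in[0,\infty]$ such that $\|a\|\le M$ and $\dist(a,\A_{B_r(x)})\le M(1+r)^{-k}$ for all integers $r\ge0$. Clearly $\|a^*\|_x=\|a\|_x$, and
\beq\label{normprop}
\|ab\|_x\ll\|a\|_x\|b\|_x\, ,\qquad\|[a,b]\|\ll\frac{\|a\|_x\|b\|_y}{(1+|x-y|)^k}\, ,
\eeq
as one sees by replacing $a$ and $b$ with local approximations. Also $\|a\|_x\le R^k\|a\|$ if $a\in\A_{B_R(x)}$ and $R\ge1$. On $\HH$, we define the seminorms
\[
[\zeta]_x=\sup\big\{\|c\,\zeta\|\ :\ c\in\A,\ c\,\Omega=0,\ \|c\|_x\le1\big\}\, .
\]
They satisfy $[\zeta]_x\le\|\zeta\|$ and $[\Omega]_x=0$, and they play the role of the norm of a discrete gradient at $x$.

\begin{Proposition}\label{Propcov}
There exist sesquilinear forms $(\beta_x)_{x\in\Z^d}$ on $\HH$, covariant under every translation that preserves $\omega$ and the interaction, such that
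\beq\label{betabound}
|\beta_x(\zeta,\zeta')|\ll[\zeta]_x[\zeta']_x
\eeq
and such that, if $\|a\|_0<\infty$ and $\zeta\in\HH$,
\beq\label{covid}
\langle(a-\omega(a))\Omega,\zeta\rangle=\sum_x\beta_x(a\Omega,\zeta)\, .
\eeq
For each $J\in\A$ with $\|J\|_x<\infty$, there exists $Y\in\A$ such that
\beq\label{Y}
\|Y\|_x\ll\|J\|_x^2\qquad\text{and}\qquad\beta_x(J\Omega,J\zeta)=\langle\Omega,Y\zeta\rangle\quad\text{for all }\zeta\in\HH\, .
\eeq
Moreover, for any finite sum $a=\sum_xa_x$ of elements of $\A$,
\beq\label{varsum}
\|(a-\omega(a))\Omega\|^2\ll\sum_x\|a_x\|_x^2\, .
\eeq
\end{Proposition}

\begin{Proposition}\label{Proploc}
{\rm (i)} If $E$ is admissible, $r\geq 0$, and $B_r(x)$ is contained in $E$ or in $E^c$, then
\[
[e^{itK_E}\Omega]_x\ll|t|(1+r)^{-d-1}\qquad\text{and}\qquad[K_E\Omega]_x\ll(1+r)^{-d-1}\, .
\]
{\rm (ii)} Let $A$ be finite, let $1\le r\le R$, and let $\eta_x=r^{-d-1}+(r^d\delta_x(A;r,R))^{1/2}$. Then
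\beq\label{loc1}
[(K_A-K_{A\cap B_R(x)})\Omega]_x\ll\eta_x\, .
\eeq
In addition, there exists $J_x\in\A_{B_R(x)}$ with $\|J_x\|\le2R^{4d}$ such that, for $|t|\le1$,
\beq\label{loc2}
[(K_A-J_x)\Omega]_x\ll\eta_x\qquad\text{and}\qquad[(1-itJ_x)e^{itK_A}\Omega]_x\ll|t|\big(\eta_x+R^{5d}|t|^{1/2}\big)\, .
\eeq
\end{Proposition}

\subsection{Proof of Proposition \ref{Propcov}}

We use the Lieb--Robinson bound in the following form (see \cite[Sections 3 and 4]{NSY}): there exists $C=C(d,\ell)$ such that, for $a\in\A_{B_r(x)}$ and $j\ge0$,
\[
\dist\big(\tau_u(a),\A_{B_{r+j}(x)}\big)\le C\|a\|(1+r)^de^{C|u|-j}\, .
\]
For a general $a$, apply this with $j=r$ to a best approximation of $a$ in $\A_{B_r(x)}$ when $r\ge2C|u|$, and use the trivial bound $\|a\|$ otherwise. This gives
\beq\label{LRnorm}
\|\tau_u(a)\|_x\ll(1+|u|)^k\|a\|_x\, .
\eeq
The same argument applies with $4k$ in place of $k$.

Choose an even real Schwartz function $f$ such that $\hat f(\lambda)=\int f(u)e^{iu\lambda}du$ equals $1$ at $\lambda=0$ and vanishes for $|\lambda|\ge\gamma$. By \eqref{gap}, $\hat f(H)=|\Omega\rangle\langle\Omega|$. The function $W(u)=-i\,{\rm sgn}(u)\int_{|u|}^\infty f(s)ds$ is bounded and rapidly decreasing, and $\lambda\hat W(\lambda)=1-\hat f(\lambda)$. Put
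\[
G=\int W(u)e^{iuH}du\, ,\qquad g_x=\int f(u)\tau_u(h_x)du-\omega(h_x)\, ,\qquad\beta_x(\zeta,\zeta')=\langle g_x\zeta,G\zeta'\rangle\, .
\]
These definitions are covariant. We have $HG=1-|\Omega\rangle\langle\Omega|$, $g_x=g_x^*$ and $g_x\Omega=0$. Moreover $\|g_x\|\ll1$ and $\dist(g_x,\A_{B_r(x)})\ll(1+r)^{-4k}$.

Let $c_x=(g_x^2)^{1/4}$, so that $c_x\Omega=0$. By operator monotonicity, $\|a^{1/4}-b^{1/4}\|\le\|a-b\|^{1/4}$ for $a,b\ge0$, and therefore $\|c_x\|_x\ll1$. Since $\tau_{-u}(c_x)\Omega=0$, the bound \eqref{LRnorm} yields
\[
|\langle g_x\zeta,e^{iuH}\zeta'\rangle|\le\|c_x\zeta\|\,\|\tau_{-u}(c_x)\zeta'\|\ll(1+|u|)^k[\zeta]_x[\zeta']_x\, .
\]
Integrating against $|W|$, we get \eqref{betabound}.

For local $a$, we have $Ha\Omega=\sum_x[h_x,a]\Omega$. This extends to all $a$ with $\|a\|_0<\infty$. Indeed, best approximations $a_r\in\A_{B_r}$ of $a$ satisfy $\|a_r\|_0\le2\|a\|_0$, so the right-hand sides converge by \eqref{normprop} and dominated convergence, and $H$ is closed. Applying the identity to $\tau_{-u}(a)$ and multiplying by $e^{iuH}$, we obtain
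\[
Ha\Omega=\sum_x[\tau_u(h_x),a]\Omega\, ,\qquad\text{with}\quad\sum_x\|[\tau_u(h_x),a]\|\ll(1+|u|)^k\|a\|_0\, .
\]
Integration against $f$ gives $Ha\Omega=\sum_x[g_x,a]\Omega=\sum_xg_xa\Omega$. Taking the scalar product with $G\zeta$ proves \eqref{covid}.

The operator $Y=\big(\int W(u)\tau_{-u}(J^*g_x)du\big)J$ satisfies \eqref{Y}, by \eqref{normprop} and \eqref{LRnorm}. Finally, if $c\,\Omega=0$ then $c\,a_x\Omega=[c,a_x]\Omega$, so that
\[
\Big[\sum_xa_x\Omega\Big]_y\ll\sum_x\frac{\|a_x\|_x}{(1+|x-y|)^k}\, .
\]
Since $k>d$, \eqref{varsum} follows from \eqref{betabound}, \eqref{covid} and Young's convolution inequality. \hfill$\square$

\subsection{Proof of Proposition \ref{Proploc}}

We shall use Lemmas \ref{Lemremove} and \ref{Lemstable} of the appendix.

\smallskip

\noindent{\it Proof of {\rm (i)}.} By \eqref{sym}, we may assume that $E\cap B_r(x)=\emptyset$. For $j\ge r$, let $E_j=E\setminus B_j(x)$, $\epsilon_j=(1+j)^{-k}$ and $m_j=|B_{j+1}\setminus B_j|$. An operator $b\in\M_{E_j}$ commutes with $\A_{B_j(x)}$, and $c\,b\,\Omega=[c,b]\Omega$ whenever $c\,\Omega=0$. Hence
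\beq\label{far}
[b\,\Omega]_x\le2\epsilon_j\|b\|\qquad\text{for }b\in\M_{E_j}\, .
\eeq
Let $U_t\in\M_{E_j}$ be the unitary of Lemma \ref{Lemremove} for the pair $E_{j+1}\subset E_j$, and let
\[
\zeta_j=e^{itK_{E_j}}\Omega-e^{itK_{E_{j+1}}}\Omega=e^{itK_{E_{j+1}}}(U_t-1)\Omega\, .
\]
Put $s=\epsilon_j^{1/2}/m_j$. If $|t|\ge s$, then \eqref{far} gives $[\zeta_j]_x\le4\epsilon_j\le4\epsilon_j|t|/s$. If $|t|<s$, then Lemma \ref{Lemremove} gives
\[
\Big\|(U_t-1)\Omega-\frac ts(U_s-1)\Omega\Big\|\ll m_j^2|t|s\, ,
\]
and \eqref{far} gives $[\zeta_j]_x\ll\epsilon_j|t|/s+m_j^2|t|s$. In both cases,
\[
[\zeta_j]_x\ll|t|\,m_j\epsilon_j^{1/2}\ll|t|(1+j)^{-d-2}\, .
\]
By \eqref{far}, $[e^{itK_{E_j}}\Omega]_x\to0$ as $j\to\infty$. Summing over $j\ge r$ proves the first bound. The second one follows on dividing by $|t|$ and letting $t\to0$, because $[\Omega]_x=0$.

\smallskip

\noindent{\it Proof of {\rm (ii)}.} Let $\tilde A=A\cap B_R(x)$, $K'=K_{A\setminus B_r(x)}$, $K''=K_{A\setminus B_R(x)}$, and
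\[
\iota=(K_A-K')\Omega\, ,\qquad\tilde\iota=(K_{\tilde A}-K_{\tilde A\setminus B_r(x)})\Omega\, .
\]
Lemma \ref{Lemstable} with $T=q^{|B_r|}r^{2d+2}$ gives $\|\iota-\tilde\iota\|\ll\eta_x$. By (i), both $[K_A\Omega-\iota]_x$ and $[K_{\tilde A}\Omega-\tilde\iota]_x$ are $\ll r^{-d-1}$. This proves \eqref{loc1}.

Let $\tilde U_t$ be the unitary of Lemma \ref{Lemremove} for the pair $\tilde A\setminus B_r(x)\subset\tilde A$, and define $J_x=(\tilde U_{s_0}-1)/(is_0)$ with $s_0=R^{-4d}$. Then $\|J_x\Omega-\tilde\iota\|\ll r^{2d}s_0\le r^{-d-1}$, so that
\beq\label{Jiota}
\|J_x\Omega-\iota\|\ll\eta_x\, .
\eeq
The first part of \eqref{loc2} follows.

For the second part, let $0<|t|\le1$ and $\Psi_t=e^{itK_A}\Omega$. By Lemma \ref{Lemremove},
\[
\|\Psi_t-e^{itK'}\Omega-it\,e^{itK'}\iota\|\ll R^{2d}t^2\, ,
\]
and $[e^{itK'}\Omega]_x\ll|t|r^{-d-1}$ by (i). It is therefore enough to show that
\beq\label{goal}
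\|e^{itK'}\iota-J_x\Psi_t\|\ll\eta_x+R^{5d}|t|^{1/2}\, .
\eeq
Let $s=|t|^{1/2}$. The last assertion of Lemma \ref{Lemremove} provides a unitary $U'_s$ which commutes with $\M_{A\setminus B_r(x)}$, hence with $K'$ and $K''$, and which satisfies $\|\iota-(is)^{-1}(U'_s-1)\Omega\|\ll R^{2d}s$. Consequently, by Lemma \ref{Lemremove} again,
\[
\|(e^{itK'}-e^{itK''})\iota\|\ll R^{2d}s+s^{-1}\|(e^{itK'}-e^{itK''})\Omega\|\ll R^{2d}|t|^{1/2}\, .
\]
Next, $J_x$ commutes with $K''$, so \eqref{Jiota} gives $\|e^{itK''}\iota-J_xe^{itK''}\Omega\|\ll\eta_x$. Finally,
\[
\|J_x(e^{itK''}\Omega-\Psi_t)\|\ll R^{4d}R^d|t|\, .
\]
These three bounds imply \eqref{goal}. \hfill$\square$

\subsection{Proof of Theorem \ref{Thbound}}

Write $V=V(A)$, $\xi=(K_A-S(A))\Omega$, $\Psi_s=e^{isK_A}\Omega$, and
\[
\phi(s)=\E\, e^{is(Z_A-S(A))}=e^{-isS(A)}\langle\Omega,\Psi_s\rangle\, ,\qquad\text{so that}\quad\phi'(s)=ie^{-isS(A)}\langle\xi,\Psi_s\rangle\, .
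\]
Let $\pi_x=(1+\dist(x,\partial A))^{-d-1}$. A ball which does not meet $\partial A$ is contained in $A$ or in $A^c$, and so is any ball of radius $0$. Hence Proposition \ref{Proploc}(i) gives
\beq\label{pi}
[K_A\Omega]_x\ll\pi_x\, ,\qquad[\Psi_s]_x\ll|s|\pi_x\, .
\eeq
Note also that $\sum_x\pi_x\ll N$ and $|\partial_rA|\ll r^dN$. In particular, \eqref{betabound} and \eqref{covid} give $V\ll N$.

Let $\epsilon$ be the factor in parentheses on the right-hand side of \eqref{mainbound}. The left-hand side is at most $t^2V$, so we may assume that $\epsilon\le1$, and then $|t|\le1$. Let $|s|\le|t|$. By \eqref{covid},
\[
\langle\xi,\Psi_s\rangle=\sum_x\beta_x(K_A\Omega,\Psi_s)\, .
\]
By \eqref{pi}, the sites $x\notin\partial_rA$ contribute $\ll|s|\sum_{x\notin\partial_rA}\pi_x^2\ll|s|N/r$.

For $x\in\partial_rA$, let $J_x$ be given by Proposition \ref{Proploc}, and let $Y_x$ be associated with $J_x$ by \eqref{Y}. Then
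\[
\beta_x(K_A\Omega,\Psi_s)-is\langle\Omega,Y_x\Psi_s\rangle=\beta_x\big((K_A-J_x)\Omega,\Psi_s\big)+\beta_x\big(J_x\Omega,(1-isJ_x)\Psi_s\big)\, .
\]
Put $\tilde\eta_x=\eta_x+R^{5d}|t|^{1/2}$. By \eqref{betabound}, \eqref{loc2} and \eqref{pi}, the modulus of the right-hand side is $\ll|s|\tilde\eta_x(\pi_x+\tilde\eta_x)$. Moreover,
\[
\sum_{x\in\partial_rA}\tilde\eta_x^2\ll N\big(r^{-2}+r^d\Theta_A(r,R)+R^{11d}|t|\big)\le N\epsilon^2\, .
\]
With $Y=\sum_{x\in\partial_rA}Y_x$, the Cauchy--Schwarz inequality now gives
\[
|\langle\xi,\Psi_s\rangle-is\langle\Omega,Y\Psi_s\rangle|\ll|s|N\epsilon\, .
\]
Since $\|Y_x\|_x\ll R^{8d+2k}\le R^{20d}$, we infer from \eqref{varsum} that
\[
|\langle\Omega,(Y-\omega(Y))\Psi_s\rangle|\le\|(Y^*-\omega(Y^*))\Omega\|\ll R^{21d}N^{1/2}\le N\epsilon\, .
\]
Therefore
\beq\label{stein}
|\langle\xi,\Psi_s\rangle-is\,\omega(Y)\langle\Omega,\Psi_s\rangle|\ll|s|N\epsilon\, .
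\eeq
The operator $Y$ does not depend on $s$, and $\langle\xi,\Psi_s\rangle=isV+o(s)$ as $s\to0$. Thus \eqref{stein} implies that $|V-\omega(Y)|\ll N\epsilon$, and then that
\[
|\phi'(s)+sV\phi(s)|\ll|s|N\epsilon\qquad\text{for }|s|\le|t|\, .
\]
To conclude, write
\[
\phi(t)-e^{-t^2V/2}=\int_0^te^{-(t^2-s^2)V/2}\big(\phi'(s)+sV\phi(s)\big)ds\, . \tag*{$\square$}
\]

\subsection{Proof of Theorems \ref{Thconvex} and \ref{Thperiodic}}

We first localize the variance. For finite $A$, let $w_x(A)={\rm Re}\,\beta_x(K_A\Omega,K_A\Omega)$. By \eqref{covid}, $V(A)=\sum_xw_x(A)$. By \eqref{betabound} and Proposition \ref{Proploc},
\begin{gather}
|w_x(A)|\ll(1+j)^{-2d-2}\qquad\text{if }B_j(x)\subset A\text{ or }B_j(x)\subset A^c\, ,\label{w1}\\
|w_x(A)-w_x(A\cap B_R(x))|\ll r^{-d-1}+\big(r^d\delta_x(A;r,R)\big)^{1/2}\, .\label{w2}
\end{gather}
Using \eqref{w1} outside $\partial_rA$, and \eqref{w2} with the Cauchy--Schwarz inequality on $\partial_rA$, we get
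\beq\label{varloc}
\Big|V(A)-\sum_{x\in\partial_rA}w_x(A\cap B_R(x))\Big|\ll|\partial A|\Big(\frac1r+r^d\sqrt{\Theta_A(r,R)}\Big)\, .
\eeq
Let now $E$ be any subset of $\Z^d$. Apply \eqref{w2} to $A=E\cap B_{R'}(x)$ with $R'\ge R$. By \eqref{delta1} and \eqref{delta2}, and since $r$ is arbitrary, the sequence $(w_x(E\cap B_R(x)))_{R\ge1}$ is Cauchy. We call its limit $w_x(E)$. It still satisfies \eqref{w1}.

In both theorems, we shall check that
\beq\label{Theta0}
\lim_{R\to\infty}\limsup_{L\to\infty}\Theta_{A_L}(r,R)=0\qquad\text{for all large }r\, ,
\eeq
and that the normalized variance converges. This is enough: in \eqref{mainbound}, take $t$ of order $|\partial A_L|^{-1/2}$, let successively $L$, $R$ and $r$ tend to infinity, and apply L\'evy's continuity theorem.

\medskip

\noindent{\bf Proof of Theorem \ref{Thconvex}.} For a unit vector $\nu$ and $s\in\R$, let $E_{\nu,s}=\{y\in\Z^d:y\cdot\nu\le s\}$. By \eqref{w1}, $|w_0(E_{\nu,s})|\ll(1+|s|)^{-2d-2}$. Hence
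\[
v(\nu)=\int_\R w_0(E_{\nu,s})\,ds
\]
is a bounded function. It is Borel because $w_0$ is a pointwise limit of functions depending on finitely many sites. The same remark applies to $\delta_0(\,\cdot\,;r,R)$. Note also that $|\partial A_L|$ is of order $L^{d-1}$.

Let $R>r$. By \eqref{delta2}, Lemma \ref{Lemcount} of the appendix applies to $F(E)={\bf 1}_{\{0\in\partial_rE\}}\delta_0(E;r,R)$. Together with translation invariance, it gives
\[
\limsup_{L\to\infty}\frac{|\partial A_L|}{L^{d-1}}\Theta_{A_L}(r,R)\le\int_{\partial P}\int_{|s|\le(r+1)\sqrt d}\delta_0(E_{\nu(z),s};r,R)\,ds\,\varsigma(dz)\, .
\]
The integrand is at most $2|B_r|\log q$, and it tends to zero as $R\to\infty$ by \eqref{delta1}. This proves \eqref{Theta0}.

Next, the function $F_{r,R}(E)={\bf 1}_{\{0\in\partial_rE\}}w_0(E\cap B_R)$ depends only on $E\cap B_R$. By Lemma \ref{Lemcount},
\[
\lim_{L\to\infty}\frac1{L^{d-1}}\sum_{x\in\partial_rA_L}w_x(A_L\cap B_R(x))=\int_{\partial P}\int_\R F_{r,R}(E_{\nu(z),s})\,ds\,\varsigma(dz)\, .
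\]
By dominated convergence, the right-hand side tends to $\sigma^2(P)$ as $R\to\infty$ and then $r\to\infty$. In view of \eqref{varloc} and \eqref{Theta0}, $V(A_L)/L^{d-1}\to\sigma^2(P)$. \hfill$\square$

\medskip

\noindent{\bf Proof of Theorem \ref{Thperiodic}.} Here $|A_L|$ and $|\partial A_L|$ are of order $L^d$. Take $r$ so large that $\partial_rE=\Z^d$, and let $R>r$. The sites $x$ such that $B_R(x)\subset LP$ belong to $\partial_rA_L$, and they exhaust this set up to $O(L^{d-1})$ sites. For such $x$, $A_L\cap B_R(x)=E\cap B_R(x)$, so $\delta_x(A_L;r,R)\le\delta_x(E;r,R)$. The last quantity depends only on the class of $x$ modulo $\Gamma$. Hence \eqref{Theta0} follows from \eqref{delta1}. For the same reason,
\[
\lim_{L\to\infty}\frac1{|A_L|}\sum_{x\in\partial_rA_L}w_x(A_L\cap B_R(x))=\frac1{|E/\Gamma|}\sum_{x\in\Z^d/\Gamma}w_x(E\cap B_R(x))\, .
\]
By \eqref{varloc}, $V(A_L)/|A_L|$ converges to $\sigma^2=|E/\Gamma|^{-1}\sum_{x\in\Z^d/\Gamma}w_x(E)$. \hfill$\square$

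\section{Appendix}

\subsection{Two estimates on conditional information}

The first lemma uses the distribution introduced by Nussbaum and Szko{\l}a \cite{NS}. Inverses of density operators are taken on their supports.

\begin{Lemma}\label{Lemremove}
Let $E'\subset E$ be admissible sets with $|E\setminus E'|\le m$, where $1\le m<\infty$. Let $U_t=e^{-itK_{E'}}e^{itK_E}\in\M_E$ and $\iota=(K_E-K_{E'})\Omega$. Then
\[
\|U_t\Omega-\Omega\|\ll m|t|\qquad\text{and}\qquad\|U_t\Omega-\Omega-it\iota\|\ll m^2t^2\, .
\]
Moreover, $U_t\Omega=U'_t\Omega$ for a unitary $U'_t$ which commutes with $\M_{E'}$.
\end{Lemma}

\noindent{\bf Proof.} Write $\HH_E=\C^D\otimes\HH_{E'}$ with $D\le q^m$, and let $\rho=\rho_E$ and $\rho'=1\otimes\rho_{E'}$. The average of the conjugates of $\rho$ by the $D^2$ Weyl unitaries of $\C^D$ is $\rho'/D$. Hence $\rho\le D\rho'$, and in particular the support of $\rho$ is contained in that of $\rho'$.

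Let $\Pi_p$ and $\Pi'_{p'}$ be the spectral projections of $\rho$ and $\rho'$ for their positive eigenvalues. The vectors $\Pi'_{p'}\Pi_p\Omega$ are orthogonal, their sum is $\Omega$, and their squared norms are $p\Tr(\Pi_p\Pi'_{p'})$. Let $\Lambda$ be a random variable equal to $\log(p'/p)$ with these probabilities. Then
\beq\label{expmom}
\E\, e^{\Lambda}\le\Tr\rho'=D\, ,\qquad\E\, e^{-\Lambda}=\Tr\big(\rho^2(\rho')^{-1}\big)\le\|(\rho')^{-1/2}\rho^{1/2}\|^2\le D\, .
\eeq
So $\P(|\Lambda|>y+\log D)\le2e^{-y}$, and $\E\Lambda^4\ll m^4$. The two bounds follow, since
\[
U_t\Omega=\sum_{p,p'}(p'/p)^{it}\,\Pi'_{p'}\Pi_p\Omega\qquad\text{and}\qquad\iota=\sum_{p,p'}\log(p'/p)\,\Pi'_{p'}\Pi_p\Omega\, .
\]
Finally, $K_{E'}$ commutes with $K_{E^c}$. Using \eqref{sym} twice, we see that $U'_t=e^{itK_{E^c}}e^{-itK_{(E')^c}}$ has the required properties. \hfill$\square$

\medskip

The second lemma is a variant of the estimates of \cite{CV}; a bound of the same nature is given by Yang \cite[Theorem 2.1]{Yang}. We include a proof, in the form we need and without assuming faithfulness.

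\begin{Lemma}\label{Lemstable}
Let $X\subset A_1\subset A_2$ be finite sets, let $\iota_j=(K_{A_j}-K_{A_j\setminus X})\Omega$, and let $\delta=S(X|A_1\setminus X)-S(X|A_2\setminus X)$. For every $T\ge1$,
\[
\|\iota_1-\iota_2\|\le\sqrt{2\delta\log T}+4\sqrt{q^{|X|}/T}\, .
\]
\end{Lemma}

\noindent{\bf Proof.} Let $\rho_j=\rho_{A_j}$, let $s_j$ be its support projection, and let $\rho_j'=1\otimes\rho_{A_j\setminus X}$, acting on $\HH_{A_j}$. On the finite-dimensional space $\A_{A_j}\Omega$, define $\Delta_j(a\Omega)=\rho'_ja\rho_j^{-1}\Omega$. This makes sense because $a\Omega=0$ if and only if $as_j=0$. We have
\[
\langle a\Omega,\Delta_ja\Omega\rangle=\Tr(\rho_j'as_ja^*)\ge0\, .
\]
Any $y\in\A_{A_1}\Omega$ can be written as $a\Omega$ with $a=as_1\in\A_{A_1}$. Since $\rho'_1$ is a partial trace of $\rho'_2$,
\beq\label{order}
\langle y,\Delta_2y\rangle\le\Tr(\rho'_2aa^*)=\Tr(\rho'_1aa^*)=\langle y,\Delta_1y\rangle\, .
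\eeq
The vectors $\Pi'_{p'}\Pi_p\Omega$ of the previous proof, for the pair $A_j\setminus X\subset A_j$, are eigenvectors of $\Delta_j$ with eigenvalues $p'/p>0$. Hence $\iota_j=(\log\Delta_j)\Omega$. Setting $y_j(\lambda)=(\lambda+\Delta_j)^{-1}\Omega$, we get
\[
\iota_1-\iota_2=\int_0^\infty(y_2-y_1)\,d\lambda\qquad\text{and}\qquad\delta=\int_0^\infty\langle\Omega,y_2-y_1\rangle\,d\lambda\, .
\]
By \eqref{order}, $\langle y_1,(\lambda+\Delta_2)y_1\rangle\le\langle\Omega,y_1\rangle$. Expanding the square, we obtain
\[
\lambda\|y_2-y_1\|^2\le\langle y_2-y_1,(\lambda+\Delta_2)(y_2-y_1)\rangle\le\langle\Omega,y_2-y_1\rangle\, .
\]
The Cauchy--Schwarz inequality then gives $\int_{1/T}^T\|y_2-y_1\|d\lambda\le\sqrt{2\delta\log T}$. For the remaining values of $\lambda$, note that
\[
\int_0^{1/T}y_j\,d\lambda=\log\big(1+\Delta_j^{-1}/T\big)\Omega\, ,\qquad\int_T^\infty\Big(\frac\Omega\lambda-y_j\Big)d\lambda=\log\big(1+\Delta_j/T\big)\Omega\, .
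\]
By \eqref{expmom} and the inequality $\log^2(1+x)\le x$ for $x\geq 0$, each of these four vectors has norm at most $\sqrt{q^{|X|}/T}$. \hfill$\square$

\subsection{Counting patterns along a convex boundary}

Recall that $E_{\nu,s}=\{y\in\Z^d:y\cdot\nu\le s\}$.

\begin{Lemma}\label{Lemcount}
Let $d\ge2$, let $P$ be a convex body, and let $A_L=LP\cap\Z^d$. Let $R\ge1$, and let $F$ be a bounded real function on the subsets of $\Z^d$ such that $(\nu,s)\mapsto F(E_{\nu,s})$ is Borel. Assume that
\begin{itemize}
\item[{\rm (a)}] $F(E)=0$ if $E\cap B_R$ is empty or equal to $B_R$;
\item[{\rm (b)}] $F(A)\le F(E)$ if $A\subset E$ and $A\cap B_R=E\cap B_R$.
\end{itemize}
Then
\[
\limsup_{L\to\infty}\frac1{L^{d-1}}\sum_{x\in\Z^d}F(A_L-x)\le\int_{\partial P}\int_\R F(E_{\nu(z),s})\,ds\,\varsigma(dz)\, .
\]
If $F(E)$ depends only on $E\cap B_R$, then the limit exists and equality holds.
\end{Lemma}

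\noindent{\bf Proof.} The last assertion follows by applying the first one to $F$ and $-F$. We work along an arbitrary sequence $L\to\infty$.

Let ${\mathbb B}(y,M)$ denote a closed Euclidean ball, where $M>2R\sqrt d$ is an integer. By (a), $F(A_L-x)$ vanishes outside the set $T_L$ of lattice points within Euclidean distance $R\sqrt d$ of $\partial(LP)$. Let $m_L(x)=\varsigma(\partial(LP)\cap{\mathbb B}(x,M))$. By Fubini's theorem,
\[
\frac1{L^{d-1}}\sum_xF(A_L-x)=\int_{\partial P}\Sigma_{L,M}(z)\,\varsigma(dz)\, ,\qquad\Sigma_{L,M}(z)=\sum_{x\in T_L\cap{\mathbb B}(Lz,M)}\frac{F(A_L-x)}{m_L(x)}\, .
\]
Since $\partial P$ is a compact Lipschitz hypersurface, for $L\ge L_0(M)$ the last sum has at most $CM^{d-1}$ terms and its denominators are at least $M^{d-1}/C$, where $C$ depends only on $P$ and $R$. So $\Sigma_{L,M}$ is uniformly bounded. By Fatou's lemma, it suffices to prove that, for almost every $z$,
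\beq\label{pointwise}
\limsup_{M\to\infty}\limsup_{L\to\infty}\Sigma_{L,M}(z)\le\int_\R f(s)\,ds\, ,\qquad\text{where }f(s)=F(E_{\nu(z),s})\, .
\eeq

Call a unit vector rational if it is proportional to an integer vector. Almost every $z\in\partial P$ has a unique supporting hyperplane. There are countably many rational vectors, and for each of them the boundary of the corresponding face of $P$, taken in the supporting hyperplane, is negligible. We may thus fix $z$ with a unique normal $\nu$, and assume that either $\nu$ is irrational or $P$ coincides with a half-space near $z$. The constants in the $O(\cdot)$ below do not depend on $L$ and $M$.

Let $Q_L=\{y\in\R^d:(y-Lz)\cdot\nu\le0\}$, a half-space which contains $LP$. For fixed $M$ and large $L$, the set $\partial(LP)\cap{\mathbb B}(Lz,3M)$ is a graph over $\partial Q_L$ passing through $Lz$, and its Lipschitz constant tends to zero as $L\to\infty$. Let $\kappa_{d-1}$ be the volume of the unit ball of $\R^{d-1}$. For large $L$, it follows that
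\[
m_L(x)=\kappa_{d-1}M^{d-1}\big(1+O(1/M)\big)\qquad\text{for all }x\in T_L\cap{\mathbb B}(Lz,M)\, .
\]
We claim that, for large $L$, the set $(Q_L\setminus LP)\cap{\mathbb B}(Lz,2M)$ contains $O(M^{d-2})$ lattice points. If $P$ is a half-space near $z$, this set is empty. Otherwise, the difference $y$ of two such points belongs to a fixed finite set and satisfies $y\cdot\nu=o(1)$. So $y\in\Z^d\cap\nu^\perp$ for large $L$, and this group has rank at most $d-2$ because $\nu$ is irrational. This proves the claim.

Hence, for all but $O(M^{d-2})$ lattice points $x\in{\mathbb B}(Lz,M)$, the sets $A_L$ and $Q_L\cap\Z^d$ agree on $B_R(x)$. For these points, (b) gives $F(A_L-x)\le f((Lz-x)\cdot\nu)$. Thus \eqref{pointwise} will follow if we show that, uniformly in $y\in\R^d$,
\beq\label{weyl}
\frac1{\kappa_{d-1}M^{d-1}}\sum_{x\in\Z^d\cap{\mathbb B}(y,M)}f((y-x)\cdot\nu)\ \longrightarrow\ \int_\R f(s)\,ds\qquad\text{as }M\to\infty\, .
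\eeq

By (a) and (b), $f$ has bounded support and is piecewise monotone, so it is Riemann integrable. We may assume that $\nu=(\nu',\nu_d)$ with $\nu_d\ne0$. Let $\bar f(s)=\sum_{n\in\Z}f(s+n\nu_d)$, and sum first over the last coordinate of $x$. Up to an error $O(M^{d-2})$, the sum in \eqref{weyl} becomes the sum of $\bar f(y\cdot\nu-x'\cdot\nu')$ over the points $x'\in\Z^{d-1}$ in a translate of $M{\mathcal E}$, where ${\mathcal E}$ is a fixed ellipsoid of volume $|\nu_d|\kappa_{d-1}$. If $\nu$ is irrational, Weyl's equidistribution theorem shows that the average of these terms tends to $|\nu_d|^{-1}\int f$, uniformly in $y$. If $\nu$ is rational, then $\Z^d\cdot\nu=\theta\Z$ for some $\theta>0$, the numbers $x'\cdot\nu'$ equidistribute in the finite group $\theta\Z/\nu_d\Z$, and $f$ is constant on each interval $[n\theta,(n+1)\theta)$. The limit is therefore the same. This proves \eqref{weyl}. \hfill$\square$

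\begin{thebibliography}{99}

\bibitem{AHS} A. Anshu, A. W. Harrow and M. Soleimanifar, Entanglement spread area law in gapped ground states. {\it Nature Physics} {\bf 18} (2022), 1362--1366. Long version: arXiv:2004.15009.

\bibitem{BM} N. Bao and J. March, The capacity of entanglement and holographic entropies at finite resources. arXiv:2608.26377 (2026).

\bibitem{BKSS} I. Bjelakovi\'c, T. Kr\"uger, R. Siegmund-Schultze and A. Szko{\l}a, The Shannon--McMillan theorem for ergodic quantum lattice systems. {\it Invent. Math.} {\bf 155} (2004), 203--222.

\bibitem{CV} E. A. Carlen and A. Vershynina, Recovery map stability for the data processing inequality. {\it J. Phys. A} {\bf 53} (2020), 035204.

\bibitem{Ch08} S. Chatterjee, A new method of normal approximation. {\it Ann. Probab.} {\bf 36} (2008), 1584--1610.

\bibitem{Ch19} S. Chatterjee, Central limit theorem for the free energy of the random field Ising model. {\it J. Stat. Phys.} {\bf 175} (2019), 185--202.

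\bibitem{CBGAS} M. Cramer, F. G. S. L. Brand\~ao, M. Gu\c{t}\u{a}, \'A. M. Alhambra and M. Scandi, A Berry--Esseen bound for quantum lattice systems. arXiv:2605.03829 (2026).

\bibitem{DPR} N. Datta, Y. Pautrat and C. Rouz\'e, Second-order asymptotics for quantum hypothesis testing in settings beyond i.i.d.\ -- quantum lattice systems and more. {\it J. Math. Phys.} {\bf 57} (2016), 062207.

\bibitem{FNW} M. Fannes, B. Nachtergaele and R. F. Werner, Finitely correlated states on quantum spin chains. {\it Comm. Math. Phys.} {\bf 144} (1992), 443--490.

\bibitem{GV} D. Goderis and P. Vets, Central limit theorem for mixing quantum systems and the CCR-algebra of fluctuations. {\it Comm. Math. Phys.} {\bf 122} (1989), 249--265.

\bibitem{Ha} M. B. Hastings, Solving gapped Hamiltonians locally. {\it Phys. Rev. B} {\bf 73} (2006), 085115.

\bibitem{KB} K. Kato and F. G. S. L. Brand\~ao, Locality of edge states and entanglement spectrum from strong subadditivity. {\it Phys. Rev. B} {\bf 99} (2019), 195124.

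\bibitem{Ki} A. Kitaev, Anyons in an exactly solved model and beyond. {\it Ann. Physics} {\bf 321} (2006), 2--111.

\bibitem{Ku} T. Kuwahara, The R\'enyi area law conjecture is false below $\alpha=1$ in high dimensions. arXiv:2610.15199 (2026).

\bibitem{LH} H. Li and F. D. M. Haldane, Entanglement spectrum as a generalization of entanglement entropy. {\it Phys. Rev. Lett.} {\bf 101} (2008), 010504.

\bibitem{LR} E. H. Lieb and M. B. Ruskai, Proof of the strong subadditivity of quantum-mechanical entropy. {\it J. Math. Phys.} {\bf 14} (1973), 1938--1941.

\bibitem{NSY} B. Nachtergaele, R. Sims and A. Young, Quasi-locality bounds for quantum lattice systems. I. {\it J. Math. Phys.} {\bf 60} (2019), 061101.

\bibitem{NS} M. Nussbaum and A. Szko{\l}a, The Chernoff lower bound for symmetric quantum hypothesis testing. {\it Ann. Statist.} {\bf 37} (2009), 1040--1057.

\bibitem{OAI} OpenAI, A two-dimensional area law from a global spectral gap. Preprint, September 2026, github.com/openai/math.

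\bibitem{St} C. Stein, A bound for the error in the normal approximation to the distribution of a sum of dependent random variables. {\it Proc. Sixth Berkeley Symp. Math. Statist. Probab.}, vol. II (1972), 583--602.

\bibitem{Ti} A. N. Tikhomirov, On the convergence rate in the central limit theorem for weakly dependent random variables. {\it Theory Probab. Appl.} {\bf 25} (1980), 790--809.

\bibitem{Yang} T. H. Yang, Modular commutator as a robust topological invariant and approximate Markovianity. arXiv:2609.09019 (2026).

\bibitem{Ya04} D. A. Yarotsky, Perturbations of ground states in weakly interacting quantum spin systems. {\it J. Math. Phys.} {\bf 45} (2004), 2134--2152.

\bibitem{Ya05} D. A. Yarotsky, Uniqueness of the ground state in weak perturbations of non-interacting gapped quantum lattice systems. {\it J. Stat. Phys.} {\bf 118} (2005), 119--144.

\end{thebibliography}

\end{document}
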